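\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bP}{\mathbb P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cU}{\mathcal U}
\newcommand{\cI}{\mathcal I}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\dbar}{\bar\partial}

\begin{document}

\title{Approximation theorems for rationally connected fibrations over Riemann surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In this paper we establish a Runge theorem, with interpolation, for the sections of a rationally connected fibration over a Riemann surface. The surface may be compact or open and may carry a real structure. Nothing is assumed about the singular fibers.

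The motivation comes from several conjectures. Graber, Harris and Starr \cite{GHS} proved that a rationally connected fibration over a complex projective curve has a section. Hassett and Tschinkel \cite{HT} conjectured that finitely many jets of the section can always be prescribed, that is, that \emph{weak approximation} holds. Lang \cite{L} conjectured that the function field of a real curve without real points is $C_1$: every form of degree $d$ in more than $d$ variables should have a non-trivial zero. Benoist and Wittenberg \cite{BW1} introduced \emph{tight approximation}, a Runge property which implies both statements, and asked whether all rationally connected varieties have it. For open Riemann surfaces, Alarc\'on and Forstneri\v c \cite{AF} conjectured that rationally connected projective manifolds are \emph{Oka-1}.

Weak approximation was proved at the smooth fibers in \cite{HT}, following \cite{KMM}. At singular fibers it was known for special classes, among them homogeneous spaces \cite{CTG}, cubic hypersurfaces \cite{Ti} and isotrivial families \cite{TZ}. Lang proved his conjecture for forms of odd degree, and degree two goes back to Witt. Tight approximation was established in \cite{BW1} for homogeneous spaces and for varieties obtained from them by fibrations and stable birational equivalence. The rationally simply connected case over $\bC$ is the subject of \cite{BW2}. For a constant target, Gournay \cite{Go} has stated a Runge theorem based on grafting rational curves; see the discussion in \cite{AF}. The field of meromorphic functions on an open Riemann surface has cohomological dimension one by a theorem of M.~Artin, see \cite{Be}, and this is weaker than being $C_1$. As far as we know the general statements were open, although very recent preprints may have escaped us.

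Our main result (Theorem~\ref{main}) reads as follows. The terminology is fixed in section~\ref{setup}.

\begin{thm*}
Let $B$ be a Riemann surface with an antiholomorphic involution $\sigma$ whose fixed locus $B^\sigma$ is compact, and let $f\colon\cX\to B$ be a rationally connected fibration. Let $K\subset B$ be compact, let $D\subset B$ be closed and discrete, and let $u$ be an equivariant holomorphic section near $K\cup D\cup B^\sigma$. Then $u$ can be approximated uniformly on $K$ by equivariant holomorphic sections over $B$ which agree with $u$ to any prescribed finite order at each point of $D$.
\end{thm*}

Tight approximation, the conjecture of Hassett and Tschinkel, Lang's conjecture for curves over $\bR$, and the conjecture of Alarc\'on and Forstneri\v c all follow. So does the $C_1$ property of the field of meromorphic functions on any connected Riemann surface. We obtain no degree bounds, and we do not treat Lang's conjecture in higher dimension or over other real closed fields.

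The method loosely resembles the proof, due to Taskinen and Vilonen \cite{TV}, of Cartan's theorems for sheaves of power series $\sum a_j(z)t^j$. They let the size of the auxiliary variable $t$, the \emph{level}, vary with $z$. They then solve the $\dbar$-equation with a constant independent of the exponent of $t$, and pass from compact sets to the whole manifold. We use none of their theorems, and we work with the non-linear sheaf of sections of $f$. For us $t$ is the coordinate on a rational curve which joins two given sections. Such curves can be chosen holomorphically over a thin annulus with coordinate $\zeta$. A constant value of $t$ cannot give a section close to both of the given ones. At the varying level $t=\zeta^N$ we get a section which is exponentially close to the first on one side of the annulus and to the second on the other. The error is removed by a $\dbar$-problem whose constants do not depend on $N$.

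Two devices are borrowed. The substitution $t=\zeta^N$ is the classical way to solve Riemann--Hilbert problems approximately, as in \cite{FG}. The correction step is modeled on the gluing of sprays in Oka theory \cite{F}. The algebraic input is a theorem of Koll\'ar and Szab\'o \cite{KS}.

Section~\ref{general} lists the results that we quote and gives two examples. Section~\ref{setup} fixes the setting. In section~\ref{circle} we construct the rational curves, and in section~\ref{levels} we use them to glue sections. Section~\ref{compact} produces sections over compact sets. The main theorem and its consequences are proved in section~\ref{final}.

\section{Some known results}\label{general}

All fields have characteristic zero. Rationally connected means geometrically irreducible and geometrically rationally connected. A morphism $c\colon\bP^1\to X$ to a smooth variety is \emph{very free} if $H^1(\bP^1,c^*T_X(-2))=0$.

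\begin{thm}[Graber--Harris--Starr]\label{GHS}
A smooth projective rationally connected variety over the field of convergent complex Laurent series has a rational point.
\end{thm}

This is the local form of \cite{GHS}. For formal series see \cite[\S7]{CT}; Greenberg's theorem \cite{Gr} then gives a convergent point.

\begin{thm}[Koll\'ar--Szab\'o]\label{KS}
Let $X$ be a smooth projective rationally connected variety over a field $k$ and let $p,q\in X(k)$. There are a geometrically irreducible $k$-variety $W$ and a family $W\times\bP^1\to X$ of very free curves which maps $W\times\{0\}$ to $p$ and $W\times\{\infty\}$ to $q$.
\end{thm}

This is often quoted in the form that $R$-equivalence on $X$ is trivial over pseudo algebraically closed fields \cite{KS}. To recover the statement above, take a regular extension $L/k$ which is pseudo algebraically closed \cite{FJ}. The field $L$ is large, so by \cite{Ko2} the $R$-equivalent points $p,q$ are joined by a single very free curve over $L$. Let $W$ be the closure of this $L$-point in the $k$-scheme of very free curves from $p$ to $q$. It is geometrically irreducible because $L/k$ is regular.

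\begin{thm}[Hogadi--Xu \cite{HX}]\label{HX}
Every hypersurface of degree $d\le n$ in $\bP^n_k$ receives a $k$-morphism from a smooth projective rationally connected $k$-variety.
\end{thm}

Indeed, such a hypersurface is a degeneration of smooth Fano hypersurfaces. It therefore contains a rationally connected $k$-subvariety by \cite{HX}, and we resolve that subvariety.

\begin{thm}[Mergelyan's theorem for sections, {\cite[\S3.8]{F}}]\label{Mer}
Let $Y\to U$ be a holomorphic submersion onto a Riemann surface. Let $S\subset U$ consist of finitely many disjoint closed smooth discs, together with finitely many disjoint smooth arcs attached transversally to them at their end points. A smooth section over $S$ which is holomorphic near the discs is a uniform limit of holomorphic sections over neighborhoods of $S$.
\end{thm}

Two examples explain the hypotheses of the main theorem.

\subsection{Example 1}
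Let $B=\bP^1$ and $\cX=B\times E$ with $E$ an elliptic curve. All global sections are constant, so approximation fails. Some condition on the fibers is needed.

\subsection{Example 2}
Let $B=\bP^1$ with its usual real structure, and let $\cX$ be the product of $B$ with the conic $x^2+y^2+z^2=0$. There is no equivariant section, as the fibers over $B^\sigma$ have no real points. This is why $u$ has to be given near $B^\sigma$.

\section{The setting}\label{setup}

Riemann surfaces are second countable but need not be connected. Let $B$ be one, with an antiholomorphic involution $\sigma$. A \emph{rationally connected fibration} is a proper holomorphic map $f\colon\cX\to B$, from a complex manifold with an antiholomorphic involution lifting $\sigma$, such that:
\begin{enumerate}
\item[(a)] no component of $\cX$ lies in a fiber, and for each relatively compact open $U\subset B$ the map $f^{-1}(U)\to U$ factors through a closed embedding in some $U\times\bP^n$;
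\item[(b)] outside a closed discrete $\sigma$-stable set $\Sigma\subset B$ the map $f$ is a submersion with rationally connected fibers.
\end{enumerate}
We also write $\sigma$ for the involution of $\cX$, and we measure distances in $\cX$ by a complete Riemannian metric. Sections are holomorphic unless we say otherwise.

A fibration without real structure is included by passing to its disjoint union with the complex conjugate fibration. Hence every statement below has a version without $\sigma$, in which $B^\sigma$ is empty.

Let $T$ be the open subscheme of the Hilbert scheme of $\bP^n$ which parametrizes smooth rationally connected subvarieties \cite[IV.3]{Ko1}, and let $\cU\to T$ be the universal family. An embedding as in (a) gives a holomorphic map from $U$ to the Hilbert scheme which sends $U\setminus\Sigma$ into $T$. Theorem~\ref{GHS} therefore shows that
\begin{equation}\label{local}
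\text{every point of $B$ has a neighborhood over which $f$ has a section.}
\end{equation}

We need two standard lemmas.

\begin{lem}\label{chart}
Let $\pi\colon Y\to U$ be a holomorphic map from a complex manifold to a Riemann surface without compact components, and let $u$ be a section. Then $\pi$ is a submersion along $u(U)$. Put $E=u^*T_{Y/U}$. There is a biholomorphism $\chi$ over $U$, from a neighborhood of $u(U)$ to a neighborhood of the zero section of $E$, such that $\chi\circ u=0$ and the vertical differential of $\chi$ along $u(U)$ is the identity. If the data are equivariant, $\chi$ can be taken equivariant.
\end{lem}

\begin{proof}
The first assertion follows from $\pi\circ u=\mathrm{id}$. The Stein submanifold $u(U)$ has a Stein neighborhood \cite{Si}. Its normal bundle is $E$. So, if $\cI$ is its ideal sheaf, the identity of $E$ is a section of $\cI/\cI^2\otimes\pi^*E$. By Cartan's theorem B this lifts to a section $\chi$ of $\cI\otimes\pi^*E$, which we view as a map to $E$ over $U$. In the equivariant case we replace $\chi$ by $\frac12(\chi+\sigma\chi\sigma)$. By the inverse function theorem $\chi$ is biholomorphic near $u(U)$.
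\end{proof}

We call $\chi$ a \emph{chart} along $u$.

\begin{lem}\label{loop}
A surjective real analytic submersion $\pi\colon Y\to\gamma$ onto a circle, with connected fibers, has a real analytic section. Over a compact interval there is a smooth section with prescribed germs at the two ends.
\end{lem}

\begin{proof}
Let $v_0,v_1$ be smooth local sections near a point $b$. We first interpolate between them. If $v_0(b)=v_1(b)$ this is done in a coordinate system. Otherwise join $v_0(b)$ to $v_1(b)$ by a smooth path $c$ in the fiber. Lift the unit vector field of the base to a vector field tangent to $v_0$ and $v_1$ near $b$, and let $\varphi$ be its flow. If $\theta$ is a smooth step from $0$ to $1$ in a short interval around $b$, then $z\mapsto\varphi_{z-b}(c(\theta(z)))$ passes from $v_0$ to $v_1$. Finitely many such steps give a smooth section $v$ over the circle or the interval.

In the case of the circle, approximate $v$ in the $C^1$ topology by a real analytic map $v'$. Then $\pi\circ v'$ is a real analytic diffeomorphism, and $v'\circ(\pi\circ v')^{-1}$ is a real analytic section.
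\end{proof}

A real analytic section of a holomorphic map over a real analytic circle in $B$ extends to a holomorphic section near the circle. By the identity theorem the extension is equivariant if the given section is.

\section{Rational curves along a circle}\label{circle}

In this section the involution plays no role. Let $A\subset B$ be a relatively compact annulus with a coordinate $\zeta$ mapping it onto a round annulus. Let $u_-$ and $u_+$ be sections over $A$, with charts $\chi_\pm$ taking values in bundles $E_\pm$. We write the points of $E_-\oplus E_+$ as $w=(w_-,w_+)$.

\begin{prop}\label{curves}
There are a circle $\gamma=\{|\zeta|=\rho\}\subset A$, a neighborhood $\Omega$ in $E_-\oplus E_+$ of the zero section over $\gamma$, and a holomorphic map $\Psi\colon\Omega\times\bP^1\to\cX$ over $B$ such that
\begin{equation}\label{ends}
\chi_-\bigl(\Psi(w,0)\bigr)=w_-\,,\qquad \chi_+\bigl(\Psi(w,\infty)\bigr)=w_+\,.
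\end{equation}
\end{prop}

\begin{proof}
After passing to a concentric subannulus we may assume that $A$ misses $\Sigma$. Then $\cX_A=f^{-1}(A)$ is the pull-back of $\cU$ by a holomorphic map $A\to T$, and $(u_-,u_+)$ is a holomorphic map $g\colon A\to\cU\times_T\cU$. Let $H$ be the $T$-scheme of very free curves in the fibers of $\cU$. Evaluation at $0$ and $\infty$ is a smooth morphism
\[
\ev\colon H\to\cU\times_T\cU\,,
\]
since the obstructions lie in $H^1(c^*T_X(-2))=0$; see \cite[II.1 and II.3]{Ko1}. Its pull-back $\ev\colon H_A\to\cX_A\times_A\cX_A$ is a submersion of complex manifolds.

Let $Z$ be the Zariski closure of $g(A)$. It is irreducible. Over the field $\bC(Z)$ we have a smooth projective rationally connected variety with two rational points. Apply Theorem~\ref{KS}, replace $W$ by its smooth locus, and spread out. We obtain a dense Zariski open set $Z^0\subset Z$, a smooth surjective morphism $W\to Z^0$ with irreducible fibers, and a morphism $W\to H$ over $\cU\times_T\cU$.

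The set $g^{-1}(Z\setminus Z^0)$ is discrete in $A$. Choose a circle $\gamma=\{|\zeta|=\rho\}$ which misses it. The pull-back of $W$ to $\gamma$ satisfies the hypotheses of Lemma~\ref{loop}. It therefore has a real analytic section, which extends holomorphically to an annulus $A'\supset\gamma$. This gives a section $\eta$ of $H_A$ over $A'$ with $\ev\circ\eta=(u_-,u_+)$.

Let $\chi_H$ be a chart along $\eta$, with values in $F=\eta^*T_{H_A/A}$. The differential of $\ev$ is a surjection $F\to E_-\oplus E_+$. As $A'$ is Stein, it has a holomorphic right inverse $\iota$. Near the zero section of $E_-\oplus E_+$ consider the map
\[
\kappa=(\chi_-,\chi_+)\circ\ev\circ\chi_H^{-1}\circ\iota\,.
\]
It preserves the fibers and fixes the zero section, and its vertical differential there is the identity. So it is invertible near the zero section. Define $\Psi(w,t)$ to be the value at $t$ of the rational curve $\chi_H^{-1}(\iota(\kappa^{-1}(w)))$. Then \eqref{ends} is the identity $\kappa(\kappa^{-1}(w))=w$.
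\end{proof}

The map $\Psi$ exists only near $\gamma$. We do not claim that it extends meromorphically to a disc bounded by $\gamma$, and we shall not need this.

\section{Gluing at a varying level}\label{levels}

Let $M\subset B$ be a closed $\sigma$-stable subsurface whose boundary $\Gamma$ is smooth, compact and disjoint from $B^\sigma$. Observe that
\begin{equation}\label{pairs}
\text{$\sigma$ exchanges the components of $\Gamma$ in pairs.}
\end{equation}
Indeed, $\sigma$ preserves $M$ and reverses the orientation of $B$. It would therefore reverse the orientation of a stable boundary circle, and so have a fixed point on it.

Let $u_-$ and $u_+$ be equivariant sections over neighborhoods of $M$ and of the closure of $B\setminus M$, respectively. Write $u$ for the section over $B\setminus\Gamma$ which equals $u_-$ inside $M$ and $u_+$ outside.

\begin{prop}\label{glue}
Let $P\subset B$ and $K\subset P\setminus\Gamma$ be compact, let $D\subset K$ be finite, and let $r\ge0$ and $\varepsilon>0$. There is an equivariant section over a neighborhood of $P$ which is $\varepsilon$-close to $u$ on $K$ and has the same $r$-jets as $u$ at the points of $D$.
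\end{prop}

The proof occupies the rest of this section. We may assume that $P$, $K$ and $D$ are $\sigma$-stable. On the components of $B$ which miss $\Gamma$ we keep $u$, so we discard these components.

\subsection{The covering}
Choose annular tubular neighborhoods of the components of $\Gamma$, permuted by $\sigma$. We take their closures to be disjoint compact annuli which miss $K$ and on which both $u_-$ and $u_+$ are defined. Let $A$ be the union of the open annuli. By \eqref{pairs} there is a holomorphic function $\zeta$ on $A$, with $\zeta\circ\sigma=\bar\zeta$, which maps each component biholomorphically onto a round annulus. We arrange that the inner end of each annulus is the one lying in $M$.

The open sets
\[
U_-=M\cup A\,,\qquad U_+=(B\setminus M)\cup A
\]
have no compact components. Let $\chi_\pm$ be equivariant charts along $u_\pm$ over $U_\pm$, with values in $E_\pm$. Fix invariant Hermitian metrics on these bundles.

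Apply Proposition~\ref{curves} to one annulus in each pair. Define $\Psi$ on the other by $\Psi(\sigma w,\bar t)=\sigma\Psi(w,t)$. After rescaling $\zeta$ on each component, the circles $\gamma$ are given by $|\zeta|=1$. Choose $a>1$ so close to $1$ that
\[
V_0=\{z\in A: a^{-2}<|\zeta|<a^2\}
\]
has compact closure in $A$, and $\Psi$ is defined near the zero section over $\overline V_0$. Put
\[
V_-=U_-\setminus\{z\in A:|\zeta|\ge a^{-1}\}\,,\qquad
V_+=U_+\setminus\{z\in A:|\zeta|\le a\}\,.
\]
The open sets $V_-$, $V_0$, $V_+$ cover $B$. We have $V_-\cap V_+=\emptyset$ and $\overline V_\pm\subset U_\pm$. The two overlaps are
\[
O_-=V_-\cap V_0=\{a^{-2}<|\zeta|<a^{-1}\}\,,\qquad
O_+=V_+\cap V_0=\{a<|\zeta|<a^2\}\,.
\]
Fix a compact $\sigma$-stable neighborhood $P'$ of $P\cup\overline V_0$.

\subsection{The linear problem}
We solve one Cousin problem on $U_-$ and a separate one on $U_+$. Both surfaces are Stein, even when $B$ is compact.

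\begin{lem}\label{cousin}
There are a constant $c_0$ and $\bR$-linear operators $\alpha_\pm$, $\beta_\pm$ with the following properties. Let $e$ be a bounded equivariant section of $E_\pm$ over $O_\pm$. Then $\alpha_\pm e$ and $\beta_\pm e$ are equivariant sections of $E_\pm$ over $V_\pm$ and over $V_0$, respectively, and
\begin{gather}
\alpha_\pm e-\beta_\pm e=e\quad\text{on }O_\pm\,,\label{split}\\
\sup_{P'\cap V_\pm}|\alpha_\pm e|+\sup_{V_0}|\beta_\pm e|\le c_0\sup_{O_\pm}|e|\,.\label{bound}
\end{gather}
Moreover, $\alpha_\pm e$ has zero $r$-jet at the points of $D\cap V_\pm$.
\end{lem}

\begin{proof}
We treat the minus sign; the other case is symmetric. Let $\theta$ be a smooth function of $|\zeta|$ which is $0$ near $|\zeta|=a^{-2}$ and $1$ near $|\zeta|=a^{-1}$. The form $e\,\dbar\theta$ is supported in a fixed compact subset of $O_-$, and we extend it by zero to $U_-$.

As $U_-$ has no compact component, $E_-$ is holomorphically trivial. For the same reason there is a holomorphic function $g$ on $U_-$ which has zeros of order $r+1$ on $D\cap U_-$ and no other zeros. Apply H\"ormander's $L^2$ existence theorem \cite[Chapter V]{H} on $U_-$, with a fixed weight, and take the solution of least norm. This gives a linear operator $S$, defined on smooth $(0,1)$-forms $\omega$ supported in our compact set, with $\dbar S\omega=\omega$. On each compact subset of $U_-$, the $L^2$ norm of $S\omega$ is bounded by a constant times $\sup|\omega|$. By the Cauchy--Pompeiu formula in local coordinates, the same holds for the supremum norm.

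Put $v=g\,S(g^{-1}e\,\dbar\theta)$ and
\[
\alpha_-e=\theta e-v\,,\qquad \beta_-e=(\theta-1)e-v\,.
\]
Here $\theta e$ is extended by zero to $V_-$, and $(\theta-1)e$ is extended by zero to $V_0$. Both sections are holomorphic, and \eqref{split} holds. The bound \eqref{bound} holds because $P'\cap\overline V_-$ and $\overline V_0$ are compact in $U_-$. Near $D$ we have $\alpha_-e=-v$, which is a holomorphic multiple of $g$. Finally we average both sections with their conjugates under $\sigma$. This makes them equivariant and preserves the other properties.
\end{proof}

\subsection{The choice of the level}
Consider the errors
\[
e_-(w,t)=\chi_-(\Psi(w,t))-w_-\,,\qquad e_+(w,t)=\chi_+(\Psi(w,t))-w_+\,.
\]
By compactness there are $\delta,\tau>0$ such that $e_-$ is holomorphic near the set where $w$ lies over $\overline V_0$, $|w|\le2\delta$ and $|t|\le2\tau$. The same holds for $e_+$ with $1/t$ in place of $t$. By \eqref{ends} the expansions
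\[
e_-(w,t)=\sum_{j\ge1}e_{-,j}(w)\,t^j\,,\qquad e_+(w,t)=\sum_{j\ge1}e_{+,j}(w)\,t^{-j}
\]
have no constant term. By Cauchy's inequalities, on $|w|\le\delta$ the size of $e_{\pm,j}$ and its Lipschitz constant along the fibers are $O((2\tau)^{-j})$.

We now let the level vary along the annuli by setting $t=\zeta^N$. Then $|t|\le a^{-N}$ on $O_-$ and $|1/t|\le a^{-N}$ on $O_+$. Assume that $a^{-N}\le\tau$. Summing the series, we find a constant $c_1$, independent of $N$, such that over $O_\pm$
\begin{equation}\label{small}
\begin{gathered}
|e_\pm(w,\zeta^N)|\le c_1a^{-N}\,,\\
|e_\pm(w,\zeta^N)-e_\pm(w',\zeta^N)|\le c_1a^{-N}|w-w'|
\end{gathered}
\end{equation}
for all $w,w'$ of norm at most $\delta$ in the same fiber.

Let $\mathcal B$ be the closed ball of radius $\delta$ in the real Banach space of bounded equivariant holomorphic sections of $E_-\oplus E_+$ over $V_0$. For $w\in\mathcal B$, write $e_\pm[w]$ for the section $z\mapsto e_\pm(w(z),\zeta(z)^N)$ over $O_\pm$. It is bounded, holomorphic and equivariant. By \eqref{bound} and \eqref{small}, for large $N$ the map
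\[
w\longmapsto\bigl(\beta_-e_-[w],\ \beta_+e_+[w]\bigr)
\]
is a contraction of $\mathcal B$ into itself. Let $w$ be its fixed point, and define an equivariant section of $f$ over $V_0$ by
\[
s_0(z)=\Psi\bigl(w(z),\zeta(z)^N\bigr)\,.
\]
On $O_\pm$ the fixed point equation and \eqref{split} give
\begin{equation}\label{match}
\chi_\pm\circ s_0=w_\pm+e_\pm[w]=\beta_\pm e_\pm[w]+e_\pm[w]=\alpha_\pm e_\pm[w]\,.
\end{equation}
The section $\alpha_\pm e_\pm[w]$ is holomorphic on all of $V_\pm$, and its norm on $P'\cap V_\pm$ is at most $c_0c_1a^{-N}$. So for large $N$ the section
\[
s_\pm=\chi_\pm^{-1}\circ\alpha_\pm e_\pm[w]
\]
is defined over $P'\cap V_\pm$. By \eqref{match}, $s_-$, $s_0$ and $s_+$ fit together to an equivariant section over the interior of $P'$. Since $K$ misses $A$, this section converges to $u$ uniformly on $K$ as $N\to\infty$. By Lemma~\ref{cousin} it has the required jets. This proves Proposition~\ref{glue}. \qed

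\section{Sections over compact sets}\label{compact}

We first disregard the involution.

\begin{prop}\label{exist}
For every compact $P\subset B$, the map $f$ has a section over a neighborhood of $P$.
\end{prop}

\begin{proof}
By \eqref{local} we can choose a smooth triangulation of $B$ whose edges miss $\Sigma$, so fine that $f$ has a section near each closed triangle. Let $\Lambda$ be the union of the edges of the finitely many triangles which meet $P$. Choose sections near small discs around the vertices of $\Lambda$, and extend them smoothly along the edges by Lemma~\ref{loop}. Theorem~\ref{Mer} then gives a section $u_+$ over an open neighborhood $U$ of $\Lambda$.

Let $B'$ be the union of $U$ and our triangles. Inside each of these triangles choose a closed smooth disc so large that the rest of the triangle, together with the boundary of the disc, lies in $U$. Let $M$ be the union of these discs, and let $u_-$ be any section near $M$. Now apply Proposition~\ref{glue}, in its version without $\sigma$, over $B'$.
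\end{proof}

\begin{prop}\label{existreal}
Assume that $B^\sigma$ is compact and that $f$ has an equivariant section near $B^\sigma$. Then $f$ has an equivariant section over a neighborhood of any compact set $P\subset B$.
\end{prop}

\begin{proof}
Let $Q$ be a compact $\sigma$-stable smooth subsurface containing $P\cup B^\sigma$ in its interior. Proposition~\ref{exist} gives a section $s$ near $Q$, which need not be equivariant.

We construct a real analytic function $\phi$ near $Q$ with $\phi\circ\sigma=-\phi$, which has $0$ as a regular value on $Q$ and does not vanish on the set
\[
R=\partial Q\cup\bigl((\Sigma\cap Q)\setminus B^\sigma\bigr)\,.
\]
The components of $R$ are exchanged in pairs, by \eqref{pairs}. So we can prescribe $\phi=\pm1$ near them. The compact curve $B^\sigma$ is two-sided, and near it we take an anti-invariant defining function. Elsewhere $\sigma$ acts freely, so an anti-invariant function is a section of a real line bundle on the quotient. A generic smooth extension is thus transverse to zero. We approximate it in $C^1$ by a real analytic function and take the anti-invariant part.

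The set $\Theta=\{\phi=0\}\cap Q$ is a disjoint union of real analytic circles in the interior of $Q$. We claim that $f$ has an equivariant section $u_-$ near $\Theta$. There are three kinds of components.
\begin{itemize}
\item Near the components of $B^\sigma$ a section is given.
\item If $\gamma$ and $\sigma\gamma$ are distinct components, we use $s$ near $\gamma$ and $\sigma s\sigma$ near $\sigma\gamma$.
\item Any other component $\gamma$ misses $\Sigma$, and $\sigma$ acts freely on it. Lemma~\ref{loop} gives a real analytic section of $f^{-1}(\gamma)/\sigma\to\gamma/\sigma$. This is an equivariant section over $\gamma$, and we extend it holomorphically.
\end{itemize}

For small $\epsilon>0$, the subsurface $M=\{|\phi|\le\epsilon\}\cap Q$ lies in the domain of $u_-$ and in the interior of $Q$. Its boundary is smooth and misses $B^\sigma$. Let $u_+$ be $s$ where $\phi>0$ and $\sigma s\sigma$ where $\phi<0$. This section is equivariant. Proposition~\ref{glue}, applied over the interior of $Q$, finishes the proof.
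\end{proof}

\section{Approximation theorems}\label{final}

We pass to the whole surface by an exhaustion.

\begin{thm}\label{main}
Let $f\colon\cX\to B$ be a rationally connected fibration with $B^\sigma$ compact. Let $K\subset B$ be compact, let $D\subset B$ be closed and discrete, and choose an integer $r_b\ge0$ for each $b\in D$. Let $u$ be an equivariant section over a $\sigma$-stable neighborhood of $K\cup D\cup B^\sigma$, and let $\varepsilon>0$. Then there is an equivariant section over $B$ which is $\varepsilon$-close to $u$ on $K$ and has the same $r_b$-jet as $u$ at every $b\in D$.
\end{thm}

\begin{proof}
We may assume that $K$, $D$ and the $r_b$ are invariant under $\sigma$ and that $B^\sigma\subset K$. Exhaust $B$ by $\sigma$-stable compact sets $K_0=K,K_1,\dots$, each contained in the interior of the next. We construct equivariant sections $s_\nu$ near $K_\nu$ which have the required jets on $D\cap K_\nu$. We begin with $s_0=u$.

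Suppose that $s_\nu$ is given. Choose a compact $\sigma$-stable smooth subsurface $M'$ in the domain of $s_\nu$ which contains $K_\nu$ in its interior and satisfies $M'\cap D=K_\nu\cap D$. The finitely many points of $D\cap(K_{\nu+1}\setminus K_\nu)$ are not fixed by $\sigma$. Add to $M'$ small disjoint closed discs around them, in conjugate pairs, and call the result $M$. Its boundary misses $B^\sigma$. Let $u_-$ be $s_\nu$ near $M'$ and $u$ near the discs.

By Proposition~\ref{existreal} there is an equivariant section $u_+$ over a $\sigma$-stable open set $B'\supset K_{\nu+1}\cup M$. Apply Proposition~\ref{glue} over $B'$, with $P=K_{\nu+1}$. We obtain a section $s_{\nu+1}$ near $K_{\nu+1}$ which has the required jets and is $2^{-\nu-2}\varepsilon$-close to $s_\nu$ on $K_\nu$.

The $s_\nu$ converge uniformly on compact sets. Their limit is an equivariant holomorphic section with the stated properties.
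\end{proof}

Now let $C$ be a smooth projective connected curve over $\bR$ or $\bC$. Let $\cX\to C$ be a flat projective morphism with $\cX$ regular and with rationally connected generic fiber. Its complex points form a rationally connected fibration. By GAGA its equivariant holomorphic sections are algebraic and defined over the ground field. Theorem~\ref{main} then says precisely that the tight approximation property of \cite{BW1} holds:

\begin{cor}
Every smooth projective rationally connected variety over the function field of a real or complex curve satisfies tight approximation.
\end{cor}

\begin{cor}
Let $C$ be a smooth projective connected curve over an algebraically closed field $k$ of characteristic zero. Every smooth projective rationally connected variety $X$ over $k(C)$ satisfies weak approximation at all places.
\end{cor}

\begin{proof}
Choose a regular projective model $\cX\to C$. We must show that finitely many finite jets of formal sections, at distinct points, are realized by a section. Formal sections pass through the locus where $\cX\to C$ is smooth. So if $k=\bC$, these jets are jets of local holomorphic sections, and Theorem~\ref{main} applies.

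In general the data are defined over a countable algebraically closed subfield $k_0$, which we embed in $\bC$. The scheme of sections with the given jets is locally of finite type over $k_0$ and has a complex point. It therefore has a $k_0$-point.
\end{proof}

\begin{cor}
Let $C$ and $\cX$ be as above, over $\bR$. Every $C^\infty$ section of $\cX(\bR)\to C(\bR)$ is a $C^\infty$ limit of algebraic sections defined over $\bR$. In particular, $\cX\to C$ has a section if and only if $\cX(\bR)\to C(\bR)$ has a $C^\infty$ section.
\end{cor}

\begin{proof}
As in the last step of the proof of Lemma~\ref{loop}, a smooth section is a $C^\infty$ limit of real analytic ones. Each of these extends to an equivariant holomorphic section near $C(\bR)$. Apply Theorem~\ref{main} with $K$ a small compact neighborhood of $C(\bR)$, and use Cauchy's inequalities.
\end{proof}

\begin{cor}
Let $F$ be either the function field of a smooth projective real curve without real points, or the field of meromorphic functions on a connected Riemann surface. Then every smooth projective rationally connected variety over $F$ has an $F$-point, and $F$ is $C_1$.
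\end{cor}

\begin{proof}
In both cases $F$ is the field of equivariant meromorphic functions on a Riemann surface $B$ with $B^\sigma=\emptyset$. Let $X\subset\bP^n_F$ be smooth and rationally connected. Outside a closed discrete subset of $B$, its equations define a smooth family of rationally connected subvarieties of $\bP^n$. Clearing denominators locally, we see that the closure of this family in $B\times\bP^n$ is analytic. Its canonical resolution \cite{BM} is equivariant, and is a finite sequence of blow-ups over each relatively compact open set. It is thus a rationally connected fibration.

Theorem~\ref{main}, with $K=D=\emptyset$, gives an equivariant section. The resulting map $B\to\bP^n$ is an $F$-point of $X$. The $C_1$ property now follows from Theorem~\ref{HX}.
\end{proof}

\begin{cor}
Every rationally connected projective manifold $X$ is Oka-1.
\end{cor}

\begin{proof}
Let $B$ be an open Riemann surface. The definition in \cite{AF} asks for approximation on Runge compact sets and jet interpolation on discrete sets by holomorphic maps $B\to X$ in a given homotopy class. Theorem~\ref{main}, applied to $B\times X\to B$, gives the approximation and the interpolation. The homotopy condition is automatic, because $X$ is simply connected \cite{KMM} and $B$ has the homotopy type of a graph.
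\end{proof}

\end{document}
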